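\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Oh}{\hat{O}}
\newcommand{\bir}{\mathrm{birth}}
\newcommand{\Settle}{\textsc{Settle}}
\newcommand{\Chase}{\textsc{Chase}}
\newcommand{\Repair}{\textsc{Repair}}

\title{Deterministic Dynamic Maximal Matching\\ in Sublinear Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that maintains a maximal matching of a fully dynamic graph with $n$ vertices and at most $m$ edges in worst-case update time $m^{1/3+o(1)}\le n^{2/3+o(1)}$. The previous best worst-case bound against an adaptive adversary, with or without randomization, was the $O(\sqrt m)$ bound of Neiman and Solomon [STOC'2013], which is linear in $n$ on dense graphs. The sublinear bounds of Bernstein et al.\ [STOC'2025] and Chuzhoy et al.\ [STOC'2026] are amortized.

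Our algorithm keeps a single matching and edits it in place. Its main tool is a \emph{ranked certificate}, a structure that lets a free vertex be rematched without reading its neighbourhood. We show how to maintain such a certificate, together with a bounded-degree subgraph that supports it, so that every batch of updates changes the subgraph by an amount almost linear in the size of the batch. This stability allows one certificate to replace another while the matching stays maximal.
\end{abstract}

\section{Introduction}

A matching is \emph{maximal} if no edge joins two free vertices. In the fully dynamic maximal matching problem the graph undergoes edge insertions and deletions, and the matching must be maximal after each of them. An update time bound is \emph{worst-case} if it holds for every single update, and \emph{amortized} if it holds only on average over the sequence.

Against an oblivious adversary the problem is well understood. Randomized algorithms achieve logarithmic \cite{BGS} and constant \cite{Sol} amortized time, and polylogarithmic worst-case time \cite{BFH}. Their analyses fail once the updates may depend on the matching.

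For \emph{approximate} matchings neither randomization nor amortization is needed. Kiss \cite{Kiss} gave deterministic algorithms with polylogarithmic worst-case update time for ratio $2+\epsilon$ and $n^{1/2+o(1)}$ worst-case update time for ratio $3/2+\epsilon$; see \cite{GSSU} for an independent result on the latter ratio. The framework of \cite{Kiss} runs several copies of an algorithm, at least one of which is up to date, and extracts a nearly maximum matching from the union of their outputs. The last step does not preserve maximality.

For maximal matching, Neiman and Solomon \cite{NS} obtained deterministic worst-case update time $O(\sqrt m)$. Bounds in terms of arboricity \cite{CHH} are no better on general graphs. On dense graphs these bounds match the trivial algorithm, which scans the neighbourhood of each vertex that loses its mate. Bernstein, Bhattacharya, Kiss and Saranurak \cite{BBKS} were the first to beat the trivial algorithm deterministically, in $\tilde O(n^{8/9})$ time. Chuzhoy, Khanna and Song \cite{CKS} improved this to $n^{1/2+o(1)}$. Both bounds are amortized. We prove a sublinear bound that holds for every update.

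\begin{theorem}\label{th:main}
There is a deterministic algorithm that maintains a maximal matching of a fully dynamic graph in worst-case update time $m^{1/3+o(1)}$. Here the graph is initially empty, and $m$ is a given upper bound on its number of edges at any time.
\end{theorem}

The matching is explicit: it is stored in one array of mates, and the time bound includes all writes to this array. To our knowledge this is the first polynomial improvement over the worst-case bound of \cite{NS} against an adaptive adversary. For $m\le n^{3/2-\Omega(1)}$ it is also smaller than the amortized bound stated in \cite{CKS}. Taking $m=n^2$ gives the following.

\begin{corollary}
A maximal matching of a fully dynamic $n$-vertex graph can be maintained deterministically in worst-case update time $n^{2/3+o(1)}$.
\end{corollary}

The theorem does not close the gap between amortized and worst-case bounds. On graphs with more than $n^{3/2}$ edges the amortized bound of \cite{CKS} is smaller than ours, and we do not reach polylogarithmic time.

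\subsection{Techniques}

Let $z\approx m^{1/3}$. We start from the following plan, which is due to \cite{CKS}. Keep a subgraph $H$ of maximum degree $z$. Call a vertex \emph{closed} if its degree in $H$ is $z$, and \emph{open} otherwise. In an edge colouring of $H$, a typical colour class covers all but about $z$ closed vertices, even after $z^2$ deletions. Following alternating paths towards such a class keeps almost all closed vertices matched. If $H$ is chosen suitably, a free vertex can then either examine all of its relevant neighbours or take an open neighbour from a vertex that is easier to rematch.

The structure is rebuilt every $z^2$ updates, and the rebuild can be run in the background. The difficulty is the switch. The old and the new structure may leave very different sets of vertices free. While the matching moves from one to the other, neither structure detects the edges between these two sets. Two ideas overcome this.

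\paragraph{A stable structure.} We never rebuild $H$. Instead we record when each open vertex became open, group the open vertices into intervals by this time, and give each interval a rank. A free closed vertex may take an open neighbour of lower rank, and the displaced vertex then has lower rank as well. The edges that cannot be handled in this way must form a sparse graph. We enforce this by closing every open vertex that has too many of them. The work is governed by the number of edges missing at the open vertices of an interval, and this number is proportional to the length of the interval. Hence intervals can be merged gradually, and $z^2$ updates change only $z^2m^{o(1)}$ edges of $H$.

\paragraph{Repairing for two certificates at once.} Since consecutive subgraphs nearly coincide, one colour class serves both the current and the next certificate. We move the matching towards this class along short alternating paths, and restore maximality after each path. Restoring maximality can damage the class and thereby interrupt later paths. A potential that is exponential in the ranks bounds this feedback. There are only $O(\sqrt{\log m})$ ranks, so the loss is subpolynomial.

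\subsection{Closest Earlier Work}

The bounded-degree subgraph, the repair along a colour class, the taking of open neighbours and the closing of a vertex by edge swaps all come from \cite{CKS}. There they give an amortized $\tilde O(n^{2/3})$ algorithm as a first step towards $n^{1/2+o(1)}$. Finding free neighbours through a low out-degree orientation is from \cite{NS}. Our schedule of merges adapts the logarithmic method \cite{BS,OvL}. What we add is the ranking by age, the stability bound of Lemma~\ref{lm:stable}, and the repair procedure of Section~\ref{sec:main}.

\section{Notations and Preliminaries}

The input $G=(V,E)$ is a simple graph with $n=|V|$ and at most $m\ge2$ edges. We may assume $n\le 2m$. Otherwise we keep a pool of $2m$ labels, give a label to a vertex when it receives its first edge, and take the label back when the vertex becomes isolated. Initialization takes $\tilde O(n)$ time. All sets are stored in balanced search trees. The notation $\tilde O$ hides polylogarithmic factors and $\Oh$ hides factors $m^{o(1)}$. Fix
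\[
z=\lceil m^{1/3}\rceil,\qquad a=2^{\lceil\sqrt{\log_2 m}\,\rceil},\qquad K=\lceil\log_a(2m)\rceil,\qquad D=2K+1 .
\]
Then $a$ and $2^D$ are both $\Oh(1)$. We divide the updates into \emph{blocks} of $z$ updates and \emph{rounds} of $z$ blocks. The graph at the end of round $r$ is $G_r$.

We use two results from the literature.

\begin{lemma}[Assadi et al.\ \cite{ABB}]\label{lm:colour}
A graph with at most $m$ edges and maximum degree at most $z$ can be partitioned into $z+1$ matchings deterministically in $m^{1+o(1)}$ time.
\end{lemma}

\begin{lemma}[Dietz and Sleator \cite{DS}]\label{lm:cups}
Consider $n$ counters, initially zero. In each step an adversary adds non-negative amounts of total at most $c$ to the counters, and then a largest counter is set to zero. No counter ever exceeds $c\,(2+\ln n)$.
\end{lemma}

If a graph has an orientation of out-degree at most $k$, then each of its subgraphs has a vertex of degree at most $2k$. Repeatedly removing a vertex of minimum degree therefore finds an orientation of out-degree at most $2k$ in near-linear time.

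\section{Ranked Certificates}\label{sec:cert}

\subsection{Definition of a Ranked Certificate}

\begin{definition}
A \emph{ranked certificate} $\Sigma=(U,\rho)$ consists of a set $U\subseteq V$ and a rank function $\rho:V\to\{0,\dots,D\}$. Vertices in $U$ are \emph{open} and the others are \emph{closed}.
\begin{itemize}
\item A pair $\{v,u\}$ is \emph{steep} if $v$ is closed, $u$ is open and $\rho(v)>\rho(u)$. All other pairs are \emph{flat}.
\item A \emph{conflict edge} is a flat edge with at least one open endpoint.
\item Given a matching $M$, a vertex is \emph{bad} if it is closed and is either free or matched along a steep edge.
\end{itemize}
\end{definition}

The number of bad vertices bounds both the number of free closed vertices and the number of steep edges in $M$.

A \emph{search structure} for $\Sigma$ stores every edge of $G$ that has an open endpoint in one of two ways. Either the edge is steep and is kept in a set $\mathrm{Steep}(v)$ at its closed endpoint $v$, or the edge is \emph{listed}. Listed edges are oriented, with out-degree at most some $\kappa$. Each vertex stores its out-neighbours and its \emph{free} in-neighbours. The structure also stores the set of free closed vertices and the set of bad vertices.

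Adding or removing an edge of $G$ or of $M$ takes $O(\log n)$ time, with one exception. A vertex that changes between free and matched must \emph{announce} this to its out-neighbours, which takes $O(\kappa\log n)$ time.

\subsection{Restoring Maximality With a Certificate}

The procedure $\Settle(v)$ does nothing if $v$ is matched. Otherwise it proceeds as follows, announcing each change at once.
\begin{enumerate}
\item Look for a free neighbour of $v$ among its out-neighbours, its free in-neighbours and the free closed vertices. If there is one, match $v$ to it and stop.
\item If $v$ is closed, go through the edges $\{v,u\}\in\mathrm{Steep}(v)$.
\begin{itemize}
\item If $u$ is free, match $v$ to $u$ and stop.
\item If $u$ is matched along a flat edge $\{u,w\}$, replace this edge by $\{v,u\}$, call $\Settle(w)$ and stop. We say that $v$ \emph{raids} $u$, and that $w$ is the \emph{victim}.
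\item If $u$ is matched along a steep edge, go on to the next edge.
\end{itemize}
\end{enumerate}

\begin{lemma}\label{lm:settle}
Let $v$ be free.
\begin{enumerate}
\item If $v$ has a free neighbour, then $\Settle(v)$ matches $v$.
\item If $u_1,\dots,u_j$ are the vertices raided by the call and its recursive calls, in this order, then $\rho(v)>\rho(u_1)>\dots>\rho(u_j)$.
\item If there are at most $h$ bad vertices throughout, the call takes $O(D(\kappa+h+1)\log n)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a free neighbour of $v$. Step 1 succeeds if $u$ is closed or $\{v,u\}$ is listed. Otherwise $u$ is open and the edge lies in $\mathrm{Steep}(v)$, so Step 2 matches $v$ no later than when it reaches this edge.

The victim $w$ of the raid on $u_i$ was matched to the open vertex $u_i$ along a flat edge. If $w$ raids in turn, it is closed, so $\rho(u_{i+1})<\rho(w)\le\rho(u_i)$. Also $\rho(u_1)<\rho(v)$, since $\{v,u_1\}$ is steep.

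The recursion thus has depth at most $D+1$. Each level tests $O(\kappa+h+1)$ vertices in Step 1, passes over at most $h$ edges in Step 2, and makes $O(1)$ announcements.
\end{proof}

\section{Maintaining a Ranked Certificate With Few Changes per Round}\label{sec:stable}

This section proves the following lemma. Its algorithm works on a private copy of the graph and receives the updates one round at a time.

\begin{lemma}\label{lm:stable}
There is a deterministic algorithm that, given the updates of round $r$, computes a subgraph $H_r\subseteq G_r$ and a ranked certificate $\Sigma_r$ in $\Oh(m)$ time, such that:
\begin{enumerate}
\item $H_r$ has maximum degree at most $z$, and the closed vertices are exactly those of degree $z$ in $H_r$;
\item every edge of $H_r$ is flat for $\Sigma_r$;
\item the conflict edges of $G_r$ have an orientation of out-degree $\Oh(z)$;
\item $|H_r\,\triangle\,H_{r-1}|\le\Lambda$, where $H_0=\emptyset$ and $\Lambda=O(Kaz^2\log n)=\Oh(z^2)$.
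\end{enumerate}
\end{lemma}

The bounds on the time and on $|H_r\triangle H_{r-1}|$ hold in every round.

\subsection{The Algorithm}

We keep a subgraph $H\subseteq G$ of maximum degree at most $z$. The \emph{deficiency} of $v$ is $\delta(v)=z-\deg_H(v)$, and $v$ is open exactly when $\delta(v)>0$. Every open vertex has an integer label $\bir(v)$. We say that $v$ is \emph{born} whenever this label is set. Initially $H$ is empty and all vertices are born with label $0$. For an interval $I$ and an integer $t$, define
\[
U_I=\{v\text{ open}:\bir(v)\in I\},\qquad U_{\le t}=U_{(-\infty,t]},\qquad Y_t=U_{\le t}\cup N_H(U_{\le t}),
\]
where $N_H(X)$ is the set of $H$-neighbours of $X$. These sets always refer to the current state. Round $r$ is processed in two stages.

\paragraph{Stage 1: replaying the updates.} Each vertex has a counter. An inserted edge is added to $G$, but not to $H$, and increments the counters of its endpoints. A deleted edge is removed from $G$ and from $H$. A vertex that thereby turns from closed to open is born with label $r$. After each block we set a largest counter to zero. If its vertex is open, that vertex is born again with label $r$.

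The counter of an open vertex has not been reset since the vertex was last born. Lemma~\ref{lm:cups} with $c=2z$ therefore gives:
\begin{equation}\label{eq:cups}
\text{at most $2z(2+\ln n)$ edges have been inserted at an open vertex since it was last born.}
\end{equation}

\paragraph{Stage 2: running the jobs.} There is a job $(j,t)$ for every level $j\in\{0,\dots,K\}$ and every positive multiple $t$ of $a^j$. Its \emph{interval} is $I=(s,t]$. For $j<K$, the number $s$ is the largest multiple of $a^{j+1}$ smaller than $t$. For $j=K$ we set $s=-\infty$.

Let $d_0=0$ and $d_{j+1}=d_j+a^j$. The \emph{window} of job $(j,t)$ consists of the $a^j$ rounds $t+d_j,\dots,t+d_{j+1}-1$. The windows of one level are disjoint, so each round lies in at most $K+1$ windows. A job makes two passes.

\begin{description}
\item[Pass 1.] Examine each vertex $u$ once. Suppose that $u\in U_{\le t}$ and that $u$ has at least $z$ neighbours $v\in U_I$ with $\bir(v)\ge\bir(u)$. Choose $\delta(u)$ of them with $\{u,v\}\notin H$, and add these edges to $H$.
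\item[Pass 2.] While $U_I$ contains a vertex not yet examined in this pass, examine such a vertex $u$ of minimum deficiency. Suppose that $u$ has at least $z$ neighbours $v\in Y_t\setminus U_{\le t}$. Choose $\delta(u)$ of them with $\{u,v\}\notin H$. For each chosen $v$, remove from $H$ one edge between $v$ and $U_{\le t}$, and add $\{u,v\}$.
\end{description}

In both passes the choice is possible, since only $z-\delta(u)$ edges at $u$ lie in $H$. We call the operation a \emph{fill} of $u$ and treat it as one step. A fill closes $u$. It keeps all degrees at most $z$ and never opens a closed vertex.

In Stage 2 we take, in any order, the jobs whose windows contain round $r$. Each continues its work until it has finished or has added at least
\[
Q=\lceil 7az^2(2+\ln n)\rceil
\]
edges to $H$ in this round.

\subsection{Properties of the Jobs}

\begin{lemma}\label{lm:shrink}
After Stage 1 of round $t$, neither $U_{\le t}$ nor $Y_t$ ever gains a vertex.
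\end{lemma}

\begin{proof}
Later births have labels larger than $t$, so $U_{\le t}$ only shrinks. Hence $Y_t$ could gain a vertex only through an edge $\{u,v\}$ added in a fill of $u$. After the fill $u$ is closed, so the vertex gained would be $u$, and we would have $v\in U_{\le t}$. We show that in this case $u$ was in $U_{\le t}\subseteq Y_t$ before the fill.

In Pass 1 we have $\bir(u)\le\bir(v)\le t$. In Pass 2 of a job $(j',t')$ we have $u\in U_{\le t'}$ and $v\notin U_{\le t'}$, so $\bir(u)\le t'<\bir(v)\le t$.
\end{proof}

\begin{lemma}\label{lm:deadline}
Every job finishes within its window.
\end{lemma}

\begin{proof}
A job $(j,t)$ that does not finish adds at least $Qa^j$ edges during its window. We show that it adds fewer. A job fills each vertex at most once, because a filled vertex leaves $U_{\le t}$ for good. So a job of level $K$ adds at most $nz\le za^K<Qa^K$ edges.

Now let $j<K$, let $I=(s,t]$ be the interval of the job, and note that $s\ge0$. Let $\Delta$ be the total deficiency of the open vertices with labels larger than $s$. At the end of round $s$ we have $\Delta=0$. In each later round, Stage 1 raises $\Delta$ by at most $3z^2$. Indeed, each deletion contributes at most $2$, and each of the at most $z$ vertices that are born again contributes at most $z$.

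We claim that no fill raises $\Delta$ up to the end of the window of $(j,t)$. A fill in Pass 1 only lowers deficiencies. A fill in Pass 2 of a job $(j',t')$ with interval $(s',t']$ moves deficiency from a vertex of $U_{(s',t']}$ to vertices of $U_{\le t'}$. This can raise $\Delta$ only if $s'<s<t'$. There are two cases.
\begin{itemize}
\item If $j'\le j$, then $s'$ and $s$ are multiples of $a^{j'+1}$ and $t'\le s'+a^{j'+1}$. So $s'<s<t'$ is impossible.
\item If $j'>j$ and $t'>s$, then $t'\ge s+a^{j+1}\ge t$. The job $(j',t')$ then starts in round $t'+d_{j'}\ge t+d_{j+1}$, after the window of $(j,t)$.
\end{itemize}
This proves the claim.

The window ends at most $a^{j+1}+d_{j+1}\le2a^{j+1}$ rounds after round $s$. Until then the increases of $\Delta$ sum to at most $W=6z^2a^{j+1}$. In particular $\Delta\le W$.

Each edge added in Pass 1 lowers $\Delta$, so Pass 1 adds at most $W$ edges. In Pass 2, when $i$ unexamined vertices remain in $U_I$, the one examined next has deficiency at most $W/i$. The value of $i$ strictly decreases from one examination to the next. So Pass 2 adds at most $W(1+\ln n)$ edges. The total is at most $W(2+\ln n)<Qa^j$.
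\end{proof}

\begin{lemma}\label{lm:sparse}
Let $I=(s,t]$ be the interval of a finished job, or any interval with $t\le0$. At any later time, the edges of $G$ with one endpoint in $U_I$ and the other in $Y_t$ have an orientation of out-degree $O(z\log n)$.
\end{lemma}

\begin{proof}
Consider such an edge $\{u,v\}$, with $u\in U_I$ and $v\in Y_t$. If it was inserted after $u$ was last born, orient it out of $u$. By \eqref{eq:cups}, this gives each vertex $O(z\log n)$ out-edges. If $t\le0$, every edge is of this kind.

Otherwise the edge was present throughout the job. The vertex $u$ was in $U_I$ throughout the job, so it was examined in Pass 2 and was not filled. By Lemma~\ref{lm:shrink}, $v$ was in $Y_t$ at that examination.

If $v$ was not in $U_{\le t}$ at that examination, orient the edge out of $u$. Since $u$ was not filled, it receives fewer than $z$ out-edges in this way.

If $v$ was in $U_{\le t}$ at that examination, then both endpoints were in $U_{\le t}$, with unchanged labels, throughout Pass 1. Orient the edge out of the endpoint $x$ that had the smaller label, breaking ties arbitrarily. The other endpoint had a label in $I$ that was at least $\bir(x)$. So it was counted when $x$ was examined in Pass 1. Since $x$ was not filled then, it receives fewer than $z$ out-edges in this way.
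\end{proof}

\subsection{Proof of Lemma~\ref{lm:stable}}

\begin{proof}
Let $H_r$ be the subgraph $H$ after Stage 2 of round $r$, and take its open vertices as the open vertices of $\Sigma_r$. Property 1 is immediate.

\emph{The ranks.} For $0\le j\le K$, let $e_j$ be the largest multiple of $a^j$ with $e_j+d_{j+1}-1\le r$. Then $r=e_0\ge e_1\ge\dots\ge e_K$. For $j<K$, the maximality of $e_{j+1}$ gives
\[
e_{j+1}+a^{j+1}+d_{j+2}-1>r\ge e_j+d_{j+1}-1,
\]
and hence $e_j-e_{j+1}<2a^{j+1}$. Cut $(e_{j+1},e_j]$ at the multiples of $a^{j+1}$. This leaves at most two pieces. A piece with right end $t>0$ is the interval of job $(j,t)$. That job has finished by Lemma~\ref{lm:deadline}, because $t\le e_j$. Likewise, $(-\infty,e_K]$ is the interval of a finished job unless $e_K\le0$.

We have partitioned $(-\infty,r]$ into at most $D$ intervals to which Lemma~\ref{lm:sparse} applies. Number them $0,1,\dots$ from left to right. The rank of an open vertex is the number of the interval that contains its label. The rank of a closed vertex is the least rank of its open $H$-neighbours, or $D$ if it has none. This gives Property 2.

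\emph{The conflict edges.} Every conflict edge can be written as $\{u,v\}$ with $u$ open and $\rho(v)\le\rho(u)$. Let $I=(s,t]$ be the interval of $u$. If $v$ is open, then $v\in U_{\le t}$. If $v$ is closed, then it has an $H$-neighbour in $U_{\le t}$. In both cases $v\in Y_t$. Summing Lemma~\ref{lm:sparse} over the intervals gives out-degree $O(Dz\log n)$, which is Property 3.

\emph{The changes.} Stage 1 removes at most $z^2$ edges from $H$. Each of at most $K+1$ jobs adds at most $Q+z$ edges, and removes no more edges than it adds. This gives Property 4.

\emph{The time.} Every vertex stores its open $H$-neighbours ordered by label. Membership in $Y_t$ can then be tested in $O(\log n)$ time. Every running job stores the vertices still to be examined in Pass 2, ordered by deficiency. A change to one edge of $H$ costs $O(K\log n)$, and a birth or closing costs $O((z+K)\log n)$. A round has $\Oh(z^2)$ such events, for a total of $\Oh(z^3)=\Oh(m)$.

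The graph $G$ is fixed during Stage 2, and a job examines each vertex at most twice. So the examinations of one job take $\tilde O(m)$ time per round. Starting a job and computing the ranks also take $\tilde O(m)$ time.
\end{proof}

\section{Maximal Matching in $\Oh(m^{1/3})$ Worst-Case Update Time}\label{sec:main}

\subsection{Algorithm Outline}

We maintain one matching $M$. The certificate $\Sigma_t$ of Lemma~\ref{lm:stable} passes through four rounds.
\begin{itemize}
\item In round $t+1$ it is \emph{computed} in the background.
\item In round $t+2$ its search structure is \emph{loaded}.
\item In round $t+3$ it is \emph{incoming}, and we reduce its number of bad vertices to $\Oh(z)$.
\item In round $t+4$ it is \emph{active}, and all calls to \Settle\ use it.
\end{itemize}
For $t\le0$, the graphs $G_t$ and $H_t$ are empty and all vertices are open with rank $0$. Every certificate has at most $2m/z\le2z^2$ closed vertices.

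In round $t+3$ the active certificate is $\Sigma_{t-1}$ and the incoming one is $\Sigma_t$. We call a vertex \emph{required} if it is closed in at least one of the two. There are at most $4z^2$ required vertices. The edges of $H_{t-1}\cap H_t$ are flat for both certificates. We partition them into $z+1$ matchings, called \emph{colour classes}. An edge deleted from $G$ after round $t$ is permanently removed from its class.

The next lemma collects the bookkeeping. It is proved in Appendix~\ref{app:pipeline}.

\begin{lemma}\label{lm:pipeline}
With $\Oh(z)$ worst-case time per update, the following can be provided in every round.
\begin{enumerate}
\item Search structures for the active and the incoming certificate. Over all structures being kept, a change to one edge of $M$ costs $O(\log n)$ time and an announcement costs $\Oh(z)$ time.
\item At the start of each block, a colour class that leaves at most $f=10z+2\Lambda/z=\Oh(z)$ required vertices uncovered.
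\end{enumerate}
\end{lemma}

\subsection{Repairing Bad Vertices Along a Colour Class}

At the start of each block let $C$ be the class given by Lemma~\ref{lm:pipeline}. During the block, an edge leaves $C$ when it is deleted from $G$ or when one of its endpoints is raided. Removals caused by raids are recorded by marking the raided vertex with the block number, and they expire at the end of the block. A vertex is \emph{covered} if it is an endpoint of an edge of $C$. Within a block, an uncovered vertex stays uncovered.

\paragraph{$\Chase(y)$, for a free vertex $y$.} Repeat the following \emph{shift} at most $z$ times, for as long as $y$ is required and covered. Let $\{y,x\}$ be its edge in $C$.
\begin{itemize}
\item If $x$ is free, add $\{y,x\}$ to $M$ and stop.
\item Otherwise replace the edge $\{x,w\}\in M$ by $\{y,x\}$, and set $y\leftarrow w$.
\end{itemize}
If the chase stops with $y$ free, this vertex is its \emph{end}. A chase is \emph{long} if it makes $z$ shifts. The end of a chase that is not long is uncovered or is not required.

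\paragraph{$\Repair(\Sigma)$, for $\Sigma$ active or incoming.}
\begin{enumerate}
\item Find a covered vertex $y$ that is bad for $\Sigma$, called the \emph{target}. If there is none, stop.
\item If $y$ is matched, remove its edge $\{y,y'\}$ from $M$.
\item Call $\Chase(y)$. Then, if $y'$ exists and is still free, call $\Chase(y')$.
\item Announce the net changes between free and matched. There are $O(1)$ of them.
\item Call \Settle\ on the ends of the chases.
\end{enumerate}

\paragraph{Handling an update.} Set
\[
P=2^D(f+8z),\qquad A=f+3P+8z,\qquad q=\lceil A/z\rceil+2 .
\]
Then $A=\Oh(z)$ and $q=\Oh(1)$. We first apply the update to the data structures. If an inserted edge has two free endpoints, we add it to $M$. If a deleted edge was in $M$, we remove it and call \Settle\ on both endpoints. These changes are announced at once. We then call \Repair\ $q$ times for the active certificate and $q$ times for the incoming one.

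\begin{lemma}\label{lm:maximal}
$M$ is maximal after every update.
\end{lemma}

\begin{proof}
Suppose that an edge $\{v,w\}$ has two free endpoints after some update. Consider the latest of the following events: the edge was inserted, $v$ became free, or $w$ became free. Both vertices have been free ever since.

The event is not the insertion, since we would have matched the edge. So suppose that $v$ became free. Then $v$ is an endpoint of a deleted edge, the victim of a raid, or the end of a chase. In each case $\Settle(v)$ was called afterwards, with all changes announced. At that time $w$ was free, so $v$ was matched by Lemma~\ref{lm:settle}. This is a contradiction.
\end{proof}

\subsection{Bounding the Number of Bad Vertices}

\begin{lemma}\label{lm:long}
A block contains at most $4z$ long chases.
\end{lemma}

\begin{proof}
We first show that an edge of $C\cap M$ stays in $M$ for as long as it stays in $C$. An edge can leave $M$ in four ways. A deletion or a raid also removes it from $C$. A shift removes an edge $\{x,w\}$ when the edge of $C$ at $x$ is a different one. Step 2 of \Repair\ removes an edge that is steep for one of the two certificates, whereas the edges of $C$ are flat for both.

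Hence a vertex $y$ that has made a shift stays matched for as long as it is covered. It makes no second shift in the block. Only required vertices make shifts, so a block has at most $4z^2$ shifts. Each long chase uses $z$ of them.
\end{proof}

\begin{lemma}\label{lm:raids}
A block contains at most $P$ raids.
\end{lemma}

\begin{proof}
In this proof, ranks and the words closed, steep and flat refer to the active certificate. Call an uncovered closed vertex \emph{anchored} if it is matched along a steep edge to another uncovered vertex. Define
\[
\Psi=\sum_x\bigl(2^{\rho(x)}-1\bigr),
\]
where $x$ ranges over the closed vertices that are uncovered and not anchored. At the start of the block $\Psi\le2^Df$, and $\Psi\ge0$ always.

Adding an edge to $M$ does not raise $\Psi$. Every edge removed by a shift or by Step 2 of \Repair\ has a covered endpoint, so these steps do not raise $\Psi$ either. A deletion from $G$ raises $\Psi$ by at most $2\cdot2^D$.

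Now consider a call $\Settle(v)$ that is not itself recursive. Suppose that it raids $u_1,\dots,u_j$, where $j\ge1$, so that $v$ is closed. Raids remove only flat edges from $M$, so every anchored vertex stays anchored. The raid on $u_i$ can uncover only the open vertex $u_i$ and its partner in $C$. If that partner is closed, its rank is at most $\rho(u_i)$, since the edges of $C$ are flat. By Lemma~\ref{lm:settle}, the number of raids plus the increase of $\Psi$ caused by newly uncovered vertices is at most
\[
\sum_{i=1}^{j}\Bigl(1+\bigl(2^{\rho(u_i)}-1\bigr)\Bigr)\le2^{\rho(v)}-1 .
\]
If $v$ was uncovered when the call began, it contributed $2^{\rho(v)}-1$ to $\Psi$, and it is anchored after the first raid. In this case $\Psi$ drops by at least $j$ over the call. If $v$ was covered, then $j$ plus the change of $\Psi$ is at most $2^D$.

A non-recursive call on a covered closed vertex follows either a deletion or a long chase. By Lemma~\ref{lm:long} there are at most $2z+4z$ such calls. The number of raids is therefore at most $2^Df+2^D\cdot2z+2^D\cdot6z=P$.
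\end{proof}

\begin{lemma}\label{lm:bad}
Let $\Sigma$ be the active or the incoming certificate, and suppose that it has $h$ bad vertices at the start of a block. Then it has at most $h+A+2$ bad vertices throughout the block, and at most $\max\{A,\,h-2z\}$ at the end.
\end{lemma}

\begin{proof}
Each deletion and each raid uncovers at most two vertices. By Lemma~\ref{lm:raids}, at most $f+2z+2P$ required vertices are uncovered at any time in the block.

Let $\Phi$ be the number of covered vertices that are bad for $\Sigma$. We treat Steps 2 and 3 of \Repair\ as one operation. Inside this operation at most two further vertices are bad at any moment.

Matching a free vertex does not make it bad, because a free closed vertex is bad already. A vertex that receives an edge of $C$ is not bad, and a raided vertex is uncovered. So a vertex enters the count $\Phi$ only by becoming free while it is covered and closed in $\Sigma$. It is then an endpoint of a deleted edge, the victim of a raid, or the end of a long chase. Over the block these add at most $2z+P+4z$ to $\Phi$.

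Each call $\Repair(\Sigma)$ that finds a target gives it an edge of $C$, and so removes one vertex from the count. Note that
\[
(f+2z+2P)+(P+6z)=A .
\]
Thus, after $i$ such calls and outside Steps 2 and 3, there are at most $h+A-i$ bad vertices. This proves the first claim.

If all $qz$ calls $\Repair(\Sigma)$ in the block find a target, the block ends with at most $h+A-qz\le h-2z$ bad vertices. Otherwise $\Phi=0$ at some moment, and the block ends with at most $A$ bad vertices.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

\begin{proof}
The matching is maximal by Lemma~\ref{lm:maximal}, and the algorithm is deterministic. It remains to bound the time.

When a certificate becomes incoming, it has at most $2z^2$ bad vertices. The round has $z$ blocks, so by Lemma~\ref{lm:bad} it has at most $A$ bad vertices when it becomes active. The certificate that is active in round $1$ has none. By Lemma~\ref{lm:bad} again, the active certificate has at most $A$ bad vertices at the start of every block and at most $2A+2$ at all times. By Lemmas~\ref{lm:settle} and~\ref{lm:pipeline}, each call to \Settle\ takes $\Oh(z)$ time.

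To find a target, \Repair\ goes through the bad vertices of its certificate until it meets a covered one. It passes over at most $f+2z+2P=\Oh(z)$ uncovered vertices. It then makes at most $2z$ shifts, $O(1)$ announcements and two calls to \Settle. So \Repair\ takes $\Oh(z)$ time.

An update consists of the work of Lemma~\ref{lm:pipeline}, at most two direct calls to \Settle, and $2q=\Oh(1)$ calls to \Repair. The total is $\Oh(z)=m^{1/3+o(1)}$.
\end{proof}

\section{Open Questions}

\textbf{Dense Graphs}: Can the amortized bound $n^{1/2+o(1)}$ of \cite{CKS} be achieved in the worst case? That algorithm refines its structure over several levels. A multi-level version of Lemma~\ref{lm:stable} would have to keep the ranks of different levels consistent, which we do not know how to do.

\medskip\noindent
\textbf{Recourse}: One update of our algorithm may change $m^{1/3+o(1)}$ edges of the matching. Is a sublinear worst-case update time possible with polylogarithmic worst-case recourse?

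\medskip\noindent
\textbf{Polylogarithmic Update Time}: Deterministic polylogarithmic worst-case time is possible for $(2+\epsilon)$-approximate matching \cite{Kiss}. Is it possible for maximal matching?

\appendix

\section{Proof of Lemma~\ref{lm:pipeline}}\label{app:pipeline}

\begin{proof}
We describe the work done for one certificate $\Sigma_t$. Only a constant number of certificates are in progress at any time.

\emph{Computing.} In round $t+1$ we give the logged updates of round $t$ to the algorithm of Lemma~\ref{lm:stable}. We classify the edges of $G_t$, and orient its conflict edges with out-degree $\Oh(z)$ as in Section 2. We colour $H_{t-1}\cap H_t$ by Lemma~\ref{lm:colour}, and store the classes in a dictionary indexed by vertex and colour. For each class we count the vertices that are closed in $\Sigma_{t-1}$ or $\Sigma_t$ and that the class leaves uncovered. All this takes $\Oh(m)$ time. Spread evenly over the $z^2$ updates of the round, it costs $\Oh(z)$ per update.

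\emph{Old and fresh edges.} Call a pair \emph{old} if it is an edge of $G_t$, and \emph{fresh} otherwise. Whenever an old pair is present in $G$, the search structure stores it according to its precomputed type. A conflict edge is listed with its precomputed orientation, and a steep edge goes into the set $\mathrm{Steep}$ of its closed endpoint.

Every fresh edge is listed. We orient it out of the endpoint that has so far received fewer fresh out-edges. At most $4z^2$ fresh edges are inserted in rounds $t+1,\dots,t+4$, so at most $4z$ vertices ever receive $z$ or more. After its first $z$ fresh out-edges, a vertex receives out-edges only towards these vertices. Since $G$ is simple, every vertex has at most $5z$ fresh out-edges at any time. Hence $\kappa=\Oh(z)$.

\emph{Loading.} In round $t+2$ we go through the edges of $G_t$ and the edges inserted in round $t+1$. Each one that is currently present and not yet stored is added to the search structure. We also go through the closed vertices and enter each into the sets of free and of bad vertices according to its current state. We remove from the colour classes the edges deleted in round $t+1$, and adjust the counts. This takes $\tilde O(m)$ time, again spread evenly over the round.

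From the start of round $t+2$, every update to $G$, change to $M$ and announcement is also applied to the part loaded so far. In particular, newly inserted edges are stored at once, and newly deleted edges leave their colour classes at once. So the structure is complete and current from the start of round $t+3$. The structures that are active and incoming in round $1$ start empty and need no loading. A structure that is no longer needed is erased in the background during the next round. At most three search structures are updated at any time, which proves the first item.

\emph{Choosing a class.} Consider round $t+3$, and let $F$ be the union of the colour classes at the start of a block. A required vertex $v$ is left uncovered by exactly $z+1-\deg_F(v)$ classes. It has degree $z$ in $H_{t-1}$ or in $H_t$. Each of those $z$ edges that is missing from $F$ lies in $H_{t-1}\triangle H_t$, or is one of the at most $3z^2$ edges deleted since round $t$. Summing over the at most $4z^2$ required vertices, the counts of the $z+1$ classes total at most
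\[
4z^2+2\Lambda+6z^2 .
\]
The smallest count is therefore at most $10z+2\Lambda/z=f$. We find it in $O(z)$ time, which proves the second item.
\end{proof}

\end{document}
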